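\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Int}{int}
\newtheorem{thmi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thmi]{Definition}
\newtheorem{quei}[thmi]{Question}
\newtheorem{remi}[thmi]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Convex Hypersurfaces And Entropy]{Convex Hypersurfaces And The Entropy Of Retrograde Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

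\begin{abstract}
We prove a Sard theorem for convexity in contact manifolds of every dimension. In any foliation by closed hypersurfaces, almost every leaf is convex unless it has a neutral limit set other than a closed orbit, or a retrograde connection of dimension at least one. Dimension here is a ratio of entropy to conformal expansion. This yields a $C^\infty$ convex approximation theorem that allows chaotic characteristic foliations. The threshold is sharp. In dimension five or greater, every closed hypersurface is $C^0$-close to an open set of non-convex hypersurfaces that lie at the threshold, and in which no heteroclinic from a negative basic set to a positive one is robust.
\end{abstract}

\maketitle

\section{Introduction}

A closed hypersurface in a contact manifold is \emph{convex} when some contact vector field crosses it transversely at every point. Giroux \cite{Gi91} showed that in dimension three every surface becomes convex after a $C^\infty$-small perturbation. In higher dimensions, Honda-Huang \cite{HH} (see also Eliashberg-Pancholi \cite{EP}) proved that a $C^0$-small perturbation suffices, but the smooth statement fails. Chaidez \cite{Ch} found hypersurfaces that are not $C^2$-limits of convex ones, and Chaidez-Huang \cite{CH} showed that these are $C^0$-dense in dimension five or greater. The density problem thus becomes a problem of recognition.

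\begin{quei}[Approximation]
Which hypersurfaces can be $C^\infty$-approximated by convex ones, and what dynamics must the others carry?
\end{quei}

\noindent The benchmark on the positive side is the following result of Breen.

\begin{thmi}\cite{Br}
A closed oriented hypersurface with Morse-Smale characteristic foliation is convex.
\end{thmi}

\noindent A Morse-Smale flow has finitely many recurrent orbits, while the known obstructions are chaotic. In this paper we show that, in the absence of neutral recurrence, convex approximation can fail only when there is a definite amount of entropy, and we find the optimal amount.

\subsection{A Sard Theorem For Convexity}
Let $\Sigma$ be a closed oriented hypersurface in a cooriented contact manifold $(Y,\xi=\ker\alpha)$ of dimension $2n+1$. A vector field $Z$ directing the characteristic foliation rescales $\lambda=\alpha|_\Sigma$, so that
\[
\mathcal{L}_Z\lambda=c\,\lambda\qquad\text{for a smooth function } c .
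\]

\begin{defi}[Signs And Reeb Dimension]
A compact invariant set $K\subset\Sigma$ is \emph{positive} if $\int c\,d\nu>0$ for every invariant probability measure $\nu$ on $K$. It is \emph{negative} if all these averages are negative, and \emph{neutral} otherwise. The \emph{Reeb dimension} of a positive or negative set is
\[
d(K)=\sup_\nu\ \frac{h(\nu)}{\left|\int c\,d\nu\right|}\qquad\text{where $h(\nu)$ is the entropy of $\nu$.}
\]
\end{defi}

\begin{defi}[Retrograde Connection]
A \emph{retrograde connection} is an orbit whose backward limit set $\omega_-$ is negative and whose forward limit set $\omega_+$ is positive. Its \emph{dimension} is $d(\omega_-)+d(\omega_+)$.
\end{defi}

\noindent These notions depend only on the oriented hypersurface. Giroux's retrograde connections between singular points have dimension zero. Our main result assumes no hyperbolicity and no genericity of the foliation.

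\begin{thmi}[Main Result]\label{thm:main}
Let $\Sigma_s$ be a smooth foliation of an open subset of a contact manifold by closed oriented hypersurfaces. For almost every $s$, one of the following holds.
\begin{itemize}
\item[(a)] $\Sigma_s$ is convex.
\item[(b)] Some orbit in $\Sigma_s$ has a neutral limit set that is not a closed orbit.
\item[(c)] $\Sigma_s$ has a retrograde connection of dimension at least one.
\end{itemize}
Moreover, for each $\theta>0$, the set of $s$ for which $\Sigma_s$ has a retrograde connection of dimension less than $\theta$ has Hausdorff dimension at most $\theta$.
\end{thmi}

The theorem has a version whose hypotheses involve a single hypersurface. For chain recurrence classes, write $K\rightsquigarrow K'$ if there are $\epsilon$-chains from $K$ to $K'$ for all $\epsilon>0$.

\begin{thmi}[Smooth Approximation]\label{thm:approx}
Suppose that $\Sigma$ has no neutral chain class, and that
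\[
d(K_-)+d(K_+)<1\qquad\text{whenever $K_-\rightsquigarrow K_+$ with $K_-$ negative and $K_+$ positive.}
\]
Then in any foliation having $\Sigma$ as a leaf, almost every leaf near $\Sigma$ is convex. In particular, $\Sigma$ is a $C^\infty$-limit of convex hypersurfaces.
\end{thmi}

\noindent The first hypothesis holds for every convex hypersurface (Corollary \ref{cor:obstruction}). The second is automatic in zero entropy, and it also permits horseshoes and non-hyperbolic classes at both ends.

\subsection{Sharpness And Basic Sets}
Our second result shows that the threshold cannot be improved in any contact manifold of dimension five or greater. A \emph{basic set} is a transitive, locally maximal hyperbolic set.

\begin{thmi}[Sharpness]\label{thm:sharp}
Let $n\ge2$. Every closed oriented hypersurface in $Y$ is carried by an arbitrarily $C^0$-small isotopy into a $C^2$-open set $\cU$ whose members $\Sigma'$ have the following properties.
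\begin{itemize}
\item[(a)] $\Sigma'$ is not convex, and it has no neutral chain class.
\item[(b)] $d(K_-)+d(K_+)\le1$ whenever $K_-\rightsquigarrow K_+$ with $K_-$ negative and $K_+$ positive.
\item[(c)] Given a negative basic set and a positive basic set of $\Sigma'$, an arbitrarily $C^\infty$-small isotopy removes every heteroclinic from the first to the second.
\end{itemize}
\end{thmi}

\noindent The conjectures of \cite[\S1.4]{Ch} and \cite[\S1.4]{CH} attribute robust non-convexity to a robust cycle between a positive and a negative basic set. Such a cycle lies in a neutral class, so none exists in $\cU$. Part (c) says considerably more. The obstruction of \cite{CH} uses only a single heteroclinic from a negative to a positive basic set, and even this weaker structure is nowhere robust in $\cU$. Thus the conjectures cannot be repaired by discarding half of the cycle. Non-hyperbolic limit sets must be allowed in Theorem \ref{thm:main}(c).

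\begin{remi}[What Remains Open]
We do not analyze alternative (b) of Theorem \ref{thm:main} further. In particular, we do not know whether a robustly neutral class produces robust cycles. Nor do we prove that every connection of dimension greater than one can be made robust.
\end{remi}

\subsection{Methods And Related Work}
We first prove an exact criterion for convexity (Proposition \ref{prop:criterion}). It extends Giroux's criterion for surfaces \cite{Gi00}, and its proof adapts the quasi-Anosov condition of Ma\~n\'e \cite{Ma} and the Lyapunov forms of Lewowicz \cite{Le}. We then show that a retrograde connection behaves like a critical point of the function that defines the foliation (Lemma \ref{lem:variation}), and we estimate the critical values with Yomdin's theory \cite{Yo}. The threshold has the same form as that of Palis-Takens \cite{PT} and Moreira-Yoccoz \cite{MY} for homoclinic bifurcations of horseshoes. A dynamical Sard theorem for laminations of surfaces appears in \cite{BCS}.

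Theorem \ref{thm:sharp} starts from a robust tangency in the manner of Smale \cite{Sm} and Williams \cite{Wi}. Lifting to the cosphere bundle turns it into a transverse intersection (compare \cite{BR}). We insert the lift as a return map, following the strategy of \cite[\S4]{CH}. We then add singular points that make the positive end resemble a Lorenz attractor \cite{GW}. Persistence of normally repelling Liouville skeleta was studied by Hozoori \cite{Ho}.

\subsection*{Outline}
Section \ref{sec:criterion} contains the convexity criterion, and Section \ref{sec:sard} proves Theorems \ref{thm:main} and \ref{thm:approx}. Section \ref{sec:model} constructs a model return map, which Section \ref{sec:plugs} modifies to prove Theorem \ref{thm:sharp}.

\section{Conformal Cocycles And Convexity}\label{sec:criterion}

In this section, we characterize convexity by the growth of $\lambda$ along individual orbits.

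\subsection{The Conformal Cocycle}
Let $R$ be the Reeb vector field of $\alpha$. The contact vector field of a function $G$ is determined by
\begin{equation}\label{eq:ham}
\alpha(X_G)=G\qquad\text{and}\qquad\iota_{X_G}d\alpha=(RG)\,\alpha-dG .
\end{equation}
Write $\Sigma$ as a regular zero set of $G$, with the sign of $G$ fixed by the orientation. We take $Z=X_G|_\Sigma$ and $c=RG|_\Sigma$. The flow $\phi_t$ of $Z$ satisfies
\[
\phi_t^*\lambda=e^{S_t}\lambda\qquad\text{where}\qquad S_t=\int_0^tc\circ\phi_\tau\,d\tau\quad\text{for all }t\in\R .
\]
At a singular point we have $dG=c\alpha$. Hence $c\ne0$ there, and singular points are never neutral.

\begin{remark}[Choices]
Let $f>0$. Replacing $(G,\alpha)$ by $(fG,\alpha)$ replaces $(Z,c)$ by $(fZ,fc)$. Replacing it by $(fG,f\alpha)$ gives $(Z,c+Z\log f)$. Thus signs are independent of choices, and so is the Reeb dimension by Abramov's formula. For a return map, the role of $c$ is played by the logarithm of the conformal factor. The divergence of $Z$ is cohomologous to $nc$, so our positive and negative sets are the Liouville invariant sets of \cite[\S3]{CH}.
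\end{remark}

\begin{remark}[Uniformity]\label{rmk:uniform}
If $K$ is positive, then there are $\kappa,C>0$ such that $S_t\ge\kappa t-C$ on every orbit segment of length $t$ that stays near $K$. The same holds for all $C^2$-close hypersurfaces. Indeed, otherwise a limit of empirical measures would violate positivity. The negative case is symmetric. A neutral set carries a measure of average zero, since invariant measures form a convex set.
\end{remark}

We use the following standard facts about chain recurrence \cite{Co}. Limit sets are chain transitive. Hausdorff limits of chain transitive sets of converging flows are chain transitive. Every chain class lies either in a given attractor or in its dual repeller.

\begin{lemma}[Framing Inequality]\label{lem:framing}
$\Sigma$ is convex if and only if $cu-Zu>0$ for some smooth function $u$ on $\Sigma$.
\end{lemma}

\begin{proof}
Every contact vector field has the form $X_u$. Evaluating $d\alpha(X_G,X_u)$ in two ways by (\ref{eq:ham}) gives $dG(X_u)=cu-Zu$ on $\Sigma$. The sign of $u$ may be changed on each component.
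\end{proof}

\subsection{The Criterion}

\begin{proposition}[Convexity Criterion]\label{prop:criterion}
$\Sigma$ is convex if and only if
\[
\inf_{t\in\R}S_t(x)=-\infty\qquad\text{for every }x\in\Sigma .
\]
\end{proposition}

\begin{proof}
Suppose that $cu-Zu\ge\kappa>0$ and that $S_t(x)$ is bounded below. The function $w(t)=e^{-S_t(x)}u(\phi_tx)$ is bounded, and $w'\le-\kappa e^{-S_t(x)}$. Hence $e^{-S_t(x)}$ is integrable over $\R$. Since $S_t(x)$ is Lipschitz in $t$, it follows that $e^{-S_t(x)}\to0$ as $t\to\pm\infty$. So $w$ is strictly decreasing and tends to zero at both ends, which is absurd.

Conversely, suppose that every infimum is $-\infty$. By compactness there is a $T_0$ such that each $x$ has a time $|t|\le T_0$ with $S_t(x)\le-1$. Let $T=jT_0$. Iterating, the minimum of $t\mapsto S_t(x)$ on $[-T,T]$ is at most $-j$. It is attained within $T_0$ of an endpoint, since otherwise it could be lowered. Therefore
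\[
\min(S_T,S_{-T})\le-j+T_0\max|c|<-\log2\qquad\text{everywhere, for $j$ large.}
\]
Now $ZS_t=c\circ\phi_t-c$, so $(c-Z)e^{-S_t}=-\partial_te^{-S_t}$. Thus the function
\[
u=\int_{-T}^0e^{-S_t}dt-\int_0^Te^{-S_t}dt\qquad\text{satisfies}\qquad cu-Zu=e^{-S_T}+e^{-S_{-T}}-2>0 .\qedhere
\]
\end{proof}

\begin{corollary}[Obstructions]\label{cor:obstruction}
A convex hypersurface has no retrograde connection and no neutral chain class. Conversely, a hypersurface with no retrograde connection and no neutral limit set is convex.
\end{corollary}

\begin{proof}
By Remark \ref{rmk:uniform}, as $t\to+\infty$ we have $S_t(x)\to+\infty$ if $\omega_+(x)$ is positive, and $S_t(x)\to-\infty$ if it is negative. As $t\to-\infty$ we have $S_t(x)\to+\infty$ if $\omega_-(x)$ is negative, and $S_t(x)\to-\infty$ if it is positive. With Proposition \ref{prop:criterion}, this gives all claims except the one about chain classes. For that, let $cu-Zu>0$. Then $Zu<0$ on $\{u=0\}$, so $u$ has constant sign on each chain class. On that class, $c-Z\log|u|=(cu-Zu)/u$ has the same sign as $u$.
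\end{proof}

\section{A Sard Theorem For Retrograde Connections}\label{sec:sard}

In this section, we prove Theorems \ref{thm:main} and \ref{thm:approx}. Both are local in $s$, so we write $\Sigma_s=G^{-1}(s)$ for a proper submersion $G$ on a collar.

\subsection{The Variation Formula}
The vector field $W=X_G-GR$ agrees with $X_{G-s}$ along $\Sigma_s$. Its flow $\phi_t$ is therefore the characteristic flow on all leaves at once, and $c=RG$ defines $S_t$ on the whole collar. We regard a compact collar as an invariant subset of a closed Riemannian manifold $M$ of dimension $D=2n+1$, to which $W$ and $c$ extend smoothly.

\begin{lemma}[Variation Formula]\label{lem:variation}
For all $a,b\ge0$, the following holds on the collar.
\[
\Big(\int_{-a}^be^{-S_t}dt\Big)\,dG=e^{-S_{-a}}\,\phi_{-a}^*\alpha-e^{-S_b}\,\phi_b^*\alpha
\]
\end{lemma}

\begin{proof}
We have $\alpha(W)=0$ and $\mathcal{L}_W\alpha=c\alpha-dG$ by (\ref{eq:ham}), and the flow preserves $G$. Hence $\frac{d}{dt}(e^{-S_t}\phi_t^*\alpha)=-e^{-S_t}dG$. Now integrate.
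\end{proof}

\begin{lemma}[Neutral Closed Orbits]\label{lem:closed}
For almost every $s$, the leaf $\Sigma_s$ has no neutral closed orbit.
\end{lemma}

\begin{proof}
Suppose that $\phi_T(x)=x$ and $S_T(x)=0$ with $T>0$. In a chart around $x$, consider
\[
\Psi(x',T',\ell)=G(x')+\ell\big(\phi_{T'}(x')-x'\big)\qquad\text{for }\ell\in(\R^D)^* .
\]
Let $\ell=\alpha_x/\int_0^Te^{-S_t(x)}dt$. Lemma \ref{lem:variation} gives $dG+\ell\circ(D\phi_T-\mathrm{Id})=0$ at $x$, and $\ell(W)=0$. So $G(x)$ is a critical value of $\Psi$. Apply Sard's theorem in countably many charts.
\end{proof}

\subsection{The Covering Estimate}
For a diffeomorphism $f$ of $M$, let $B_T(x,\epsilon)$ be the open set of points whose iterates $f^i$ stay within distance $\epsilon$ of $f^i(x)$ for $0\le i\le T$. We need the reparametrization theorem of Yomdin and Gromov.

\begin{theorem}[Reparametrization]\label{thm:yomdin}\cite{Yo,Gr,Bu}
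Let $f$ be a $C^\infty$ diffeomorphism of $M$ and let $\gamma>0$. For every sufficiently small $\epsilon$ there is a constant $C$ with the following property. Every $B_T(x,2\epsilon)$ is covered by the images of at most $Ce^{\gamma T}$ maps $\sigma:[0,1]^D\to M$ of class $C^1$ such that
\[
\|D(f^i\circ\sigma)\|\le\epsilon/\sqrt D\qquad\text{for }0\le i\le T .
\]
\end{theorem}

\noindent The usual statement has the derivative bound $1$. The version above follows by subdividing the cube.

\begin{proposition}[Covering Estimate]\label{prop:cover}
Let $K_-$ and $K_+$ be a negative and a positive compact invariant subset of a leaf, and let $\theta>d(K_-)+d(K_+)$. Then they have open neighborhoods $N_\pm$ in $Y$ such that
\[
E(N_-,N_+)=\{G(x)\,:\,\omega_-(x)\subset N_-\text{ and }\omega_+(x)\subset N_+\}
\]
has Hausdorff dimension at most $\theta$.
\end{proposition}

\begin{proof}
Let $f=\phi_1$, and let $J$ be a Lipschitz constant for $S_1$. Choose $a_\pm>d(K_\pm)$ with $a_-+a_+<\theta$. Choose $\kappa>0$ with $|\int c\,d\nu|>\kappa$ for all invariant probability measures on $K_\pm$. Then choose $\gamma$, and then $\epsilon$, so small that Theorem \ref{thm:yomdin} applies and
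\begin{equation}\label{eq:constants}
a_-+a_++2\gamma/\kappa<\theta\,(1-2J\epsilon/\kappa).
\end{equation}
We also take $\epsilon$ small enough that all points considered below lie in the collar.

\smallskip
\noindent\textbf{Step 1: Neighborhoods.}
By the variational principle, the pressure of the potential $-a_+S_1$ on $K_+$ is
\[
\sup_\nu\Big(h(\nu)-a_+\int c\,d\nu\Big)\le-\big(a_+-d(K_+)\big)\kappa<0 .
\]
We use the description of pressure by spanning sets. For large $m$, it gives finitely many points $y_j\in K_+$ such that the sets $B_m(y_j,\epsilon)$ cover $K_+$ and
\begin{equation}\label{eq:kraft}
\ell_j=S_m(y_j)\ge\kappa m\qquad\text{and}\qquad\sum_je^{-a_+\ell_j}\le1 .
\end{equation}
Let $N_+$ be the union of these sets. Define $N_-$ in the same way, using $f^{-1}$, $S_{-m}$ and $a_-$. Then $E(N_-,N_+)$ is contained in the union over $k$ of the sets $G(A_k)$, where
\[
A_k=\{x\,:\,f^{i}(x)\in N_+\text{ and }f^{-i}(x)\in N_-\text{ for all }i\ge k\}.
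\]
Fix $k$. It suffices to bound the upper box dimension of $G(A_k)$. Let $L$ be large. Below, $C$ denotes constants that are independent of $L$.

\smallskip
\noindent\textbf{Step 2: Coding.}
Given $x\in A_k$, choose indices $j_1,j_2,\dots$ such that $f^{k+(i-1)m}(x)\in B_m(y_{j_i},\epsilon)$. Stop at the first $p$ with $\ell_{j_1}+\dots+\ell_{j_p}\ge L$, and set $T_+=k+pm$. No word obtained in this way is a proper prefix of another. So by (\ref{eq:kraft}), the weights $\exp(-a_+\sum_i\ell_{j_i})$ of these words sum to at most one. Each weight is at least $C^{-1}e^{-a_+L}$, so there are at most $Ce^{a_+L}$ words. Also $pm\le L/\kappa+m$.

Code the past in the same way, obtaining a time $T_-$. Finally, fix a finite partition of $M$ into sets whose images under $f^i$ have diameter less than $2\epsilon$ for $|i|\le k$. The two words and the partition divide $A_k$ into at most $Ce^{(a_-+a_+)L}$ pieces. Each piece has times $T_\pm\le L/\kappa+C$, and its points stay $2\epsilon$-close at all integer times in $[-T_-,T_+]$.

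\smallskip
\noindent\textbf{Step 3: Oscillation Of $G$.}
Apply Theorem \ref{thm:yomdin} to the image of a piece under $f^{-T_-}$. We find that the piece is covered by at most $Ce^{2\gamma L/\kappa}$ maps $\sigma$ with
\[
\|D(f^i\circ\sigma)\|\le\epsilon/\sqrt D\qquad\text{for }-T_-\le i\le T_+ .
\]
Discard those that miss the piece. Every point in the image of a remaining $\sigma$ stays within $\epsilon$ of an orbit of the piece. It therefore follows the coded orbit segments within $2\epsilon$. Consequently, on the image of $\sigma$,
\[
S_{T_+},\ S_{-T_-}\ \ge\ (1-2J\epsilon/\kappa)L-C .
\]
The integral in Lemma \ref{lem:variation} is bounded below by its part over $[0,1]$. That lemma, with $a=T_-$ and $b=T_+$, now gives
\[
\|d(G\circ\sigma)\|\le Ce^{-(1-2J\epsilon/\kappa)L}.
\]
So $G(A_k)$ is covered by $Ce^{(a_-+a_++2\gamma/\kappa)L}$ intervals of length $Ce^{-(1-2J\epsilon/\kappa)L}$. Letting $L\to\infty$ and using (\ref{eq:constants}) finishes the proof.
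\end{proof}

\subsection{Proofs Of Theorems \ref{thm:main} And \ref{thm:approx}}
Fix a countable base for the topology of $Y$, and let $N_\pm$ range over finite unions of its members. Let $E_\theta$ be the union of those sets $E(N_-,N_+)$ that have Hausdorff dimension at most $\theta$. The union is countable, so $\dim E_\theta\le\theta$, and $E=\bigcup_{\theta<1}E_\theta$ has measure zero. By compactness, the neighborhoods in Proposition \ref{prop:cover} can be shrunk to belong to this countable family.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Sigma_s$ has a retrograde connection of dimension less than $\theta$. Applying Proposition \ref{prop:cover} to its limit sets gives $s\in E_\theta$. This proves the last assertion. Now let $s$ lie outside $E$ and outside the null set of Lemma \ref{lem:closed}. If (b) and (c) both fail, then $\Sigma_s$ has no neutral limit set and no retrograde connection. It is then convex by Corollary \ref{cor:obstruction}.
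\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $\Sigma=\Sigma_0$. Suppose that there are non-convex leaves $\Sigma_{s_k}$ with $s_k\to0$ and $s_k\notin E$. If infinitely many had neutral limit sets, then a Hausdorff limit of these sets would be chain transitive and carry a measure of average zero. This is excluded by hypothesis. So by Corollary \ref{cor:obstruction}, we may assume that $\Sigma_{s_k}$ has a retrograde connection through a point $x_k$.

Pass to a subsequence along which the sets $\omega_\pm(x_k)$ converge. The limits lie in chain classes $K_\pm$ of $\Sigma$. Taking limits of measures, $K_-$ carries a measure of non-positive average, so it is negative. Likewise $K_+$ is positive. The orbits of the $x_k$ show that $K_-\rightsquigarrow K_+$. Hence Proposition \ref{prop:cover} applies to $K_\pm$ with some $\theta<1$. For large $k$ we have $\omega_\pm(x_k)\subset N_\pm$, so $s_k\in E$. This is a contradiction.
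\end{proof}

\section{A Model Return Map}\label{sec:model}

In this section, we construct a contactomorphism whose recurrence we can list, and we realize it as a return map near any hypersurface. From now on $n\ge2$. A compact set is \emph{trapping} if it is mapped into its interior.

\subsection{Extension By Dilations}
Let $\delta_t$ denote either the homotheties $x\mapsto e^{-t}x$ of $\R^n$, or the contact dilations
\[
\delta_t(\zeta,x,y)=(e^{-t}\zeta,\,e^{-t/2}x,\,e^{-t/2}y)\qquad\text{of }\R^{2n-1}\text{ with }\alpha_0=d\zeta+\tfrac12(y\,dx-x\,dy).
\]
In the second case all isotopies are contact isotopies. A compact set $B$ is \emph{star-shaped} if $\delta_t(B)\subset\Int B$ for all $t>0$.

\begin{lemma}[Extension]\label{lem:extension}
Let $B$ be star-shaped, and let $g$ be the endpoint of a compactly supported isotopy with $g(B)\subset\Int B$. For all large $T$, there is an isotopy supported in $\delta_{-T}(\Int B)$ whose endpoint $\varphi$ satisfies $\delta_T\circ\varphi=g$ on $B$. Every orbit of $\delta_T\circ\varphi$ enters $B$.
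\end{lemma}

\begin{proof}
The track of $g(B)$ under $\delta_{-t}$ for $0\le t\le T$ is a compact subset of $\delta_{-T}(\Int B)$. Cut off the generating vector field, or its Hamiltonian, outside this track. This gives a map $\psi$ supported in $\delta_{-T}(\Int B)$ and equal to $\delta_{-T}$ on $g(B)$. Let $\varphi=\psi\circ g$. For large $T$, the isotopy leading to $g$ is also supported in $\delta_{-T}(\Int B)$. Then $\delta_T\circ\varphi$ maps $\delta_{-T}(B)$ onto $B$ and equals $\delta_T$ elsewhere.
\end{proof}

\subsection{The Base Diffeomorphism}
We start from the Plykin diffeomorphism $F_0$ of $S^2$, obtained as a quotient of a derived-from-Anosov map of the torus \cite[\S17.2]{KH}. After passing to a power, it preserves orientation, and its chain recurrent set consists of four fixed sources and a hyperbolic attractor $A_0$. The attractor is locally the product of an unstable arc and a Cantor set. Its stable foliation comes from a linear foliation of the torus, so it is smooth.

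\begin{construction}[Base Map]\label{con:base}
We modify $F_0$ in four steps.

\smallskip
\noindent\textbf{Step 1: Sources.}
Make $F_0$ linear near each source by a $C^1$-small perturbation. The linear part expands some Euclidean norm. By polar decomposition, it is joined to $\mathrm{diag}(e,e^2)$ through linear maps that expand this norm. Traversing this path slowly as a function of $\log|x|$, we arrange that $F_0$ is the time-one map of $x_1\partial_1+2x_2\partial_2$ near each source. No recurrence is created.

\smallskip
\noindent\textbf{Step 2: A Saddle.}
Near one source, change the $\partial_1$-component of this vector field so that on the $x_1$-axis it has three zeros, with derivatives $1,-1,1$. Since $|x_2|$ still increases, the only new recurrence consists of two sources and a saddle $P$ with multipliers $e^{-1},e^2$. Both branches of $W^u(P)$ converge to $A_0$.

\smallskip
\noindent\textbf{Step 3: A Tangency.}
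Let $V'$ be a trapping neighborhood of $A_0$ in its basin. The curve $W^u(P)$ meets the open set $\Int V'\setminus F_0(V')$. Choose a small disc there, with coordinates in which the stable leaves are $\{x_2=\text{const}\}$. Post-compose $F_0$ with a diffeomorphism supported in this disc that carries an arc of $W^u(P)$ onto an arc of the parabola $x_2=x_1^2$ through the origin. The new map $F_1$ agrees with $F_0$ on $V'$, and the inverses agree outside $V'$. So the chain recurrent set and the stable foliation on $V'$ are unchanged, and $W^u(P)$ now contains the parabolic arc.

\smallskip
\noindent\textbf{Step 4: Higher Dimensions.}
Remove a small round disc about one of the other sources, leaving a trapping disc $D^2$. Choose $e^{-1}>\mu_3>\dots>\mu_n>0$. Consider the embedding
\[
F_1\times\mathrm{diag}(\mu_3,\dots,\mu_n)\qquad\text{of}\qquad B^n=D^2\times[-1,1]^{n-2}\quad\text{into its interior.}
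\]
It preserves orientation, so it is isotopic to the inclusion. Lemma \ref{lem:extension} extends it to a diffeomorphism $F$ of $\R^n$ that equals a contracting homothety outside a compact set.
\end{construction}

The chain recurrent set of $F$ consists of the attractor $A=A_0\times0$ and finitely many hyperbolic fixed points, each with distinct positive multipliers. The basin $U$ of $A$ carries a smooth stable foliation $\cF$ of codimension one.

\begin{lemma}[Boxes]\label{lem:boxes}
There is a compact neighborhood $V$ of $A$, and there are finitely many charts $\cB_i\cong(-1,1)_z\times\R^{n-1}_x$, relatively compact in $U\cap\Int B^n$, with the following properties. The plaques of $\cF$ are the level sets of $z$, the set $V\cap\cB_i$ lies in $\{|x|<1\}$, and the sets $\{|z|<1/3\}\subset\cB_i$ cover $V$.
\end{lemma}

\begin{proof}
The set $A_0$ contains no stable arc. By compactness, a small neighborhood $V_0$ of $A_0$ contains no stable arc of a given small length. So each point of $V_0$ lies on a short stable arc with both ends outside $V_0$. Thicken these arcs to foliation boxes and take the product with $(-3/4,3/4)^{n-2}$. Let $V=V_0\times[-1/2,1/2]^{n-2}$. Reparametrize the plaques by $\R^{n-1}$ and pass to a finite subcover.
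\end{proof}

\subsection{The Cosphere Lift}
The lift of $F$ to the cosphere bundle $S^*\R^n$ is the contactomorphism
\[
\tilde F(x,[\eta])=(F(x),[\eta\circ DF^{-1}])\qquad\text{with conformal factor}\qquad|\eta|/|\eta\circ DF^{-1}| .
\]
On $S^*U$ define $r([\eta])=\|\eta|_{T\cF}\|/|\eta|$. The zero set $\cS$ of $r$ is a smooth $n$-manifold that doubly covers $U$. The leaves of $\cF$ lift to Legendrians in $\cS$, which we again call leaves. Let $\cA\subset S^*A$ be the set of rays that annihilate the unstable bundle of $A$.

\begin{lemma}[Lift]\label{lem:lift}
Let $V_+\subset U$ be compact.
\begin{itemize}
\item[(a)] Outside $S^*A$, the chain recurrent set of $\tilde F$ consists of finitely many hyperbolic fixed points.
\item[(b)] $\cA$ is a negative attractor that attracts all of $S^*U\setminus\cS$. There are $r_1,\kappa>0$ such that $r\circ\tilde F^m\ge\min(r_1,e^{\kappa m}r)$ on $S^*V_+$ for all large $m$.
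\item[(c)] On $\cS|_{V_+}$, the map $\tilde F^m$ contracts the leaves, and multiplies the contact form, by factors that tend uniformly to zero and to infinity, respectively.
\item[(d)] The unstable manifold of some negative fixed point $\tilde P$ meets $\cS$ transversely at some point.
\end{itemize}
\end{lemma}

\begin{proof}
Over a fixed point of $F$, the chain recurrent rays are the eigencovectors. Their multipliers are those of $F$ together with ratios of distinct ones. This gives (a).

For (b), let $v$ be a unit normal to $\cF$ at a point of $V_+$, and let $v_m$ be the unit vector along $DF^mv$. The length of $DF^mv$ grows exponentially, and $v_m$ is uniformly transverse to $\cF$ and approaches the unstable bundle. So $\eta_m=\eta\circ DF^{-m}$ satisfies, for some $C,\kappa>0$,
\[
|\eta_m(v_m)|\le Ce^{-\kappa m}|\eta|,\qquad\|\eta_m|_{T\cF}\|\ge C^{-1}e^{\kappa m}\|\eta|_{T\cF}\|,\qquad|\eta_m|\le C\big(\|\eta_m|_{T\cF}\|+|\eta_m(v_m)|\big).
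\]
These give $1/r(\eta_m)\le C+C^3e^{-2\kappa m}/r(\eta)$, and hence the stated inequality. They also show that $[\eta_m]\to\cA$ uniformly on compact sets disjoint from $\cS$. Covectors in $\cA$ grow exponentially, so $\cA$ is negative. Covectors in $\cS$ decay exponentially, which gives (c).

For (d), write $x'=(x_3,\dots,x_n)$. Over the parabolic arc, the conormal bundle of $W^u(P)$ contains the disc
\[
(t,w)\mapsto\big((t,t^2,0),\,[-2t\,dx_1+dx_2+w\cdot dx']\big).
\]
Since $\mu_j<e^{-1}$, its backward iterates converge to a ray $\tilde P$ over $P$ that is dual to the multiplier $e^{-1}$. The conformal factor at $\tilde P$ is $e^{-1}$, so $\tilde P$ is negative. Near the origin, the relevant sheet of $\cS$ is $\{(x,[dx_2])\}$. The disc meets it transversely at $t=w=0$.
\end{proof}

\begin{lemma}[Compactification]\label{lem:compact}
There is a compactly supported contact isotopy of $\R^{2n-1}$ with endpoint $g$, a star-shaped trapping set $B$, and a contact embedding $S^*B^n\subset\Int B$ on which $g=\tilde F$. Outside $S^*A$, the chain recurrent set of $g|_B$ consists of finitely many hyperbolic fixed points.
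\end{lemma}

\begin{proof}
View the standard contact sphere $S^{2n-1}$ as the set of rays in $\R^n_q\times\R^n_p$. The substitution
\[
x=\frac q{|p|}-\frac{(q\cdot p)\,p}{2|p|^3},\qquad\eta=|p|\,p\qquad\text{gives}\qquad\eta\,dx=\tfrac12(p\,dq-q\,dp).
\]
It identifies $\{p\ne0\}$ with $S^*\R^n$, and the lift of $x\mapsto a^2x$ with the map induced by $(q,p)\mapsto(aq,p/a)$. So $\tilde F$ extends to the sphere, fixing the repelling Legendrian $\{p=0\}$ pointwise.

Consider the contact flow induced by $(q_i,p_i)\mapsto(e^{it}q_i,e^{-it}p_i)$ for $i=1,\dots,n$, where $i$ is the index. Cut off its Hamiltonian outside a small neighborhood of $\{p=0\}$, and pre-compose $\tilde F$ with the resulting flow for a short time. The composite $g$ still increases $|p|/|q|$ on that neighborhood. Near $\{p=0\}$ it is induced by $(a_iq_i,p_i/a_i)$ with $a_1<\dots<a_n<1$. So the only added chain recurrent points are the hyperbolic fixed points $(\pm e_i,0)$.

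At $o=(e_1,0)$ the differential is diagonal in an orthonormal basis, with entries $a_j/a_1$ for $j>1$ and $1/(a_1a_j)$. All of these exceed one. So the complement $B$ of a small round cap about $o$ is trapping. The Cayley transform identifies $S^{2n-1}\setminus\{o\}$ with $\R^{2n-1}$. In complex coordinates $\mathbf z=q+\sqrt{-1}\,p$, it identifies the dilations with the flow of a positive multiple of $z_1\mathbf z-o$. Along this flow $\mathrm{Re}\,z_1$ strictly decreases away from $\pm o$, so $B$ is star-shaped.

Finally, $g$ is contact isotopic to the identity through maps that fix $o$. Cut off this isotopy outside the track of $B$.
\end{proof}

\subsection{Realization}
We use the theorem of Honda-Huang in the following form \cite[\S3]{EP}. After a $C^0$-small isotopy, the characteristic foliation of any closed oriented hypersurface has finitely many singular points, all hyperbolic, and admits a Lyapunov function.

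\begin{proposition}[Realization]\label{prop:realization}
Let $g$ be the endpoint of a compactly supported contact isotopy of $\R^{2n-1}$ with a star-shaped trapping set $B$. Any closed oriented hypersurface is carried by a $C^0$-small isotopy to a hypersurface $\Sigma_1$ that has a local section contactomorphic to $B$ with return map $g$. The chain recurrent set of $\Sigma_1$ consists of the suspension of that of $g|_B$ and finitely many hyperbolic singular points.
\end{proposition}

\begin{proof}
Apply the theorem of Honda-Huang and pick a sink. All further changes take place in a small trapping neighborhood of it. In Darboux coordinates with $\alpha=dz+p\,dq$, the hypersurface is a graph $z=k(q,p)$, where $k$ vanishes to second order at the origin. Taking $G=k-z$ gives the characteristic vector field
\[
Z_k:\qquad\dot q=k_p,\qquad\dot p=-p-k_q .
\]

\noindent\textbf{Step 1: A Radial Sink.}
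For $k_0=-\frac12p\cdot q$, the field $Z_{k_0}$ is radial. Replace $k$ by $k_0+\chi(k-k_0)$. Here $\chi$ vanishes near $0$, equals one outside a small ball, and satisfies $|d\chi|\le\epsilon/|(q,p)|$. The new field differs from $\chi Z_k+(1-\chi)Z_{k_0}$ by $O(\epsilon|(q,p)|)$. A quadratic Lyapunov function for $Z_k$ therefore remains one. So we may assume that $k=k_0$ near the origin.

The contact dilations $(z,q,p)\mapsto(\epsilon^2z,\epsilon q,\epsilon p)$ preserve the graph of $k_0$. Hence any compactly supported isotopy of this graph in $\R^{2n+1}$ can be scaled down to a $C^0$-small isotopy of our hypersurface. It remains to construct one such isotopy.

\smallskip
\noindent\textbf{Step 2: A Closed Orbit.}
Let $(\varrho,\vartheta)$ be polar coordinates in the $(q_1,q_2)$-plane, and let $q'=(q_3,\dots,q_n)$. Choose a compactly supported function $a(\varrho)\ge0$ with $a'\ge-1/4$, equal to $\varrho$ near $0$ and to $1/2$ near $1$. We require that $a-\varrho/2$ has the sign of $1-\varrho$ for $\varrho>0$. Set
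\[
v=\beta(q')\big(a(\varrho)\,\partial_\varrho+\tfrac{2\pi}{T}\,\beta_1(\varrho)\,\partial_\vartheta\big)\qquad\text{and}\qquad k=k_0+\chi(p)\;p\cdot v(q).
\]
Here $\beta,\chi,\beta_1$ are bump functions, with $\beta=\chi=1$ near $0$ and $\beta_1=1$ on $[0,2]$. If $\beta$ varies slowly and $T$ is large, then $\langle Dv\,w,w\rangle\ge-\frac13|w|^2$ for all $w$. Then
\[
\dot p=-\tfrac12p-\chi\,Dv^{\top}p\qquad\text{gives}\qquad\langle p,\dot p\rangle\le-\tfrac16|p|^2 .
\]
On $\{p=0\}$ we have $\dot q=-q/2+v$, so $|q'|$ decreases. On $\{p=q'=0\}$ we have $\dot\varrho=a-\varrho/2$. Thus the chain recurrent set consists of the origin, which is hyperbolic, and the circle $\{\varrho=1,\ p=q'=0\}$.

Near this circle let $x=(\varrho-1,q')$, with dual momenta $y$. Let $t=T\vartheta/2\pi\in\R/T\mathbb{Z}$, with dual momentum $\sigma$. Then $k=\sigma-\frac12x\cdot y$. Putting $\zeta=z+\frac12x\cdot y$, we get
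\[
\alpha=\sigma\,dt+\alpha_0\qquad\text{and the hypersurface is}\qquad\{\sigma=\zeta\}.
\]

\noindent\textbf{Step 3: The Return Map.}
In these coordinates, a graph $\{\sigma=-H_t(\zeta,x,y)\}$ has characteristic vector field $\partial_t+X_{H_t}$. Our hypersurface corresponds to $H=-\zeta$, which generates $\delta_t$. Take $T$ large enough for Lemma \ref{lem:extension}. Let $\varphi_t$, for $t\in[0,T]$, be the isotopy from that lemma, made stationary near the endpoints. The path
\[
t\mapsto\delta_t\circ(\delta_\tau\circ\varphi_t\circ\delta_{-\tau})
\]
has a $T$-periodic Hamiltonian $H_t$. For large $\tau$, the difference $H_t+\zeta$ is uniformly small and is supported in a small trapping solid torus around the circle. Replace the hypersurface by the graph of $-H_t$. The return map is now conjugate by $\delta_\tau$ to $\delta_T\circ\varphi_T$. This map equals $g$ on $B$, and all its orbits enter $B$.
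\end{proof}

\section{Singular Plugs And Sharpness}\label{sec:plugs}

In this section, we prove Theorem \ref{thm:sharp}. The connection from $\tilde P$ to $\cS$ in Lemma \ref{lem:lift}(d) will be the robust obstruction. We place singular points across $\cS$ so that no basic set can account for it.

\subsection{Walls}
Fix $V$ and $\cB_i$ as in Lemma \ref{lem:boxes}, and a compact set $V_+\subset U\cap B^n$ whose interior contains $V$ and the closures of the boxes. By Lemma \ref{lem:lift}(d) and iteration, there is a point $w_0$ over $\Int V$ at which $W^u(\tilde P)$ meets $\cS$ transversely.

In each $\cB_i$ choose one plaque with $-2/3<z<-1/3$ and one with $1/3<z<2/3$. A leaf contains only countably many plaques. So we may choose them on distinct leaves, none of which meets the projected orbit of $w_0$. Their lifts to $\cS$, two for each plaque, are called \emph{walls}.

Near a wall, after translating $z$ and possibly changing its sign, we have contact coordinates $(z,x,y)\mapsto((z,x),[dz+y\,dx])$. In them $\cS=\{y=0\}$ and the wall is $\{z=y=0\}$. Let
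\[
\Pi=\{|z|\le10\rho_1,\ |x|\le9,\ |y|\le\rho_1\}.
\]
For small $\rho_1$, the sets $\Pi$ of different walls are disjoint, lie in $\{r<r_1/2\}$, and miss the backward orbit of $w_0$. On them $r$ is comparable to $|y|$, with constants independent of $\rho_1$.

\subsection{The Plug}
Let $g$ and $B$ be as in Lemma \ref{lem:compact}. Apply Proposition \ref{prop:realization} to $g^m$, where $m$ is large, to obtain $\Sigma_1$. We call $B$ \emph{the section}. Identify a flow box leaving it with $[1,3]_\tau\times B$. Parametrize the flow so that it is $\tau\partial_\tau$ on this box and has constant return time.

On $[1,3]\times\Pi$, the hypersurface is defined by the Liouville form $\lambda=\tau(dz+y\,dx)$. In the coordinates $\hat x=x/\tau$, $\hat y=\tau^2y$ and $\hat z=z-x\cdot y$, we have
\[
\lambda=\tau\,d\hat z+2\hat y\,d\hat x+\hat x\,d\hat y .
\]
A neighborhood in $Y$ is modelled on the contact form $ds+\lambda$ (see \cite[\S2.2]{CH}). So if $H$ is compactly supported and $C^0$-small, its graph is a $C^0$-small deformation carrying the Liouville form $\lambda+dH$. The Liouville vector field is
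\begin{equation}\label{eq:plug}
\dot\tau=\tau+H_{\hat z},\qquad\dot{\hat z}=-H_\tau,\qquad\dot{\hat x}=-\hat x-H_{\hat y},\qquad\dot{\hat y}=2\hat y+H_{\hat x}.
\end{equation}
For $\rho\ll\rho_1$, we take
\[
H=-\rho\,\psi(\hat z/\rho)\;b(\tau)\;\chi_1(\hat x)\;\chi_2(\hat y/\rho_1)
\]
with the following ingredients.
\begin{itemize}
\item The function $\psi$ is supported in $[-1,1]$. It equals the identity near $0$, has no other zero in $(-1,1)$, and satisfies $\psi'\le1$.
\item The function $b\ge0$ is supported in $(1,3)$. It satisfies $b(\tau)>\tau$ on an interval $(\tau_1,\tau_2)$ and $b(\tau)<\tau$ off its closure. On $[\tau_1,\tau_2]$ we have $0<b'<2$, and $b'(\tau_1)>1>b'(\tau_2)$.
\item The bump function $\chi_1$ equals one on $\{|\hat x|\le2\}$ and is supported in $\{|\hat x|<3\}$. The bump function $\chi_2$ equals one near $0$ and is supported in the open unit ball.
\end{itemize}
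We call $[1,3]\times\Pi$, with the field (\ref{eq:plug}), a \emph{plug}. Let $h$ be its partially defined holonomy from $\tau=1$ to $\tau=3$.

\begin{lemma}[Plug]\label{lem:plug}
For $\rho$ sufficiently small, the following hold.
\begin{itemize}
\item[(a)] The norm $|\hat x|$ decreases at a definite rate wherever $|\hat x|\ge1/2$. On $\{|\hat x|<2\}$ we have $\dot{\hat y}=2\hat y$. On $\{\hat y=0,\ |\hat x|<2\}$ the flow preserves the foliation by level sets of $(\tau,\hat z)$, and $\dot{\hat x}=-\hat x$.
\item[(b)] The chain recurrent set of the maximal invariant set of the plug consists of two positive hyperbolic singular points. Their eigenvalues are $-1$ in the $\hat x$-directions, $2$ in the $\hat y$-directions, and two numbers in $(-1,2)$.
\item[(c)] One of them, the \emph{saddle}, has an $n$-dimensional stable manifold that contains the part $\{|x|<2\}$ of the wall.
\item[(d)] On $\{|x|<1\}$, the map $h$ is defined wherever $y\ne0$. It multiplies $|y|$ by at least $1/9$ and the form $dz+y\,dx$ by at least $1/3$. On $\{y=0\}$ it stretches the leaves by at most $3$.
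\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from (\ref{eq:plug}), since $H_{\hat y}=O(\rho/\rho_1)$. It confines the maximal invariant set to the plane $\hat x=\hat y=0$. There the field is
\[
\dot\tau=\tau-\psi'(\hat z/\rho)\,b(\tau),\qquad\dot{\hat z}=\rho\,\psi(\hat z/\rho)\,b'(\tau).
\]
At a zero we have $b\ge\tau$ and $\psi'>0$. Hence $b'>0$, so $\psi=0$, and so $\hat z=0$. The zeros are therefore $(\tau_1,0)$ and $(\tau_2,0)$, with eigenvalues $1-b'(\tau_i)$ and $b'(\tau_i)$. They are a saddle and a source of the planar field. That field has divergence one, so it has no closed orbit or homoclinic loop. The Poincar\'e-Bendixson theorem now gives (b). The segment $\{\hat z=0,\ \tau<\tau_1\}$ converges to the saddle, which gives (c).

For (d), an orbit with $\hat y\ne0$ leaves the plug by (a) and (b). Let $t\ge0$ be the passage time. Then $\hat y$ is multiplied by $e^{2t}$ and the Liouville form by $e^t$. On $\{\hat y=0\}$, the coordinate $\hat x$ is multiplied by $e^{-t}$. Converting back to $(x,y)$ at $\tau=3$ gives the three bounds.
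\end{proof}

\subsection{The Invariant Manifold}
Let $\Sigma_2$ be the result of inserting a plug at every wall. Its return map is $g^m\circ h$, where $h$ is the identity off the sets $\Pi$.

\begin{lemma}[Recurrence]\label{lem:recurrence}
For large $m$, the flow on $\Sigma_2$ has an attractor $\mathcal{I}$ with the following properties.
\begin{itemize}
\item[(a)] The chain classes outside $\mathcal I$ are finitely many hyperbolic singular points and closed orbits.
\item[(b)] Each chain class in $\mathcal I$ lies in the suspension $\hat\cA$ of $\cA$, which is a negative attractor, or in a positive compact invariant set $\Lambda$.
\item[(c)] $\Lambda$ is the maximal invariant set of a compact $(n+1)$-manifold $Q$ that is tangent to $Z$, with $Z$ pointing strictly inward along $\partial Q$. The interior of $Q$ contains $\cS|_V$ and the part $\{|x|\le1\}$ of each wall.
\item[(d)] Over $\Lambda$, the normal bundle of $Q$ is uniformly expanded and dominates $TQ$. There is a dominated splitting $TQ=E^{ss}\oplus E^c$, where $E^{ss}$ is tangent to the leaves and uniformly contracted, and $E^c$ has rank two and contains $Z$.
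\end{itemize}
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: Chain Classes.}
Take $m$ so large that $F^m(V_+)\subset\Int V$. The orbit segments of $\Sigma_1$ that run from $S^*V_+$ to the section fill a region containing the plugs. This region is forward invariant for both flows, and its maximal invariant set $\mathcal I$ for the new flow is an attractor. Orbits that avoid the region are unchanged, which gives (a).

By Lemmas \ref{lem:lift}(b) and \ref{lem:plug}(d), for large $m$ we have
\[
r\circ g^m\circ h\ge\min(r_1,2r)\qquad\text{on }S^*V\setminus\cS .
\]
So an orbit that crosses $S^*V\setminus\cS$ eventually has $r\ge r_1$ at every crossing. From then on it avoids the plugs and converges to $\hat\cA$. The plugs miss $\hat\cA$, so it remains a negative attractor. Let $\Lambda$ be its dual repeller in $\mathcal I$. Orbits in $\Lambda$ cross the section only in $\cS|_{\Int V}$. By Lemma \ref{lem:plug}(a), they meet the plugs only in $\{\hat y=0,\ |\hat x|<1\}$.

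\smallskip
\noindent\textbf{Step 2: The Manifold.}
Let $\hat\cS$ be the manifold swept out by $\cS|_{\Int V_+}$ under the old flow. Consider orbits of the new flow that start in $\cS|_V$, or in the part $\{\hat y=0,\ |\hat x|<2\}$ of a plug. They stay in the part of $\hat\cS$ where the new field is tangent to it, and they return to the section over $\Int V$. Hence $\Lambda$ is an attractor in $\hat\cS$, and it attracts these orbits. Choose a smooth trapping neighborhood of $\Lambda$ in $\hat\cS$. Flowing it backward for a long time gives $Q$ as in (c). Near $\Lambda$, the leaves form an invariant foliation of $Q$, with tangent bundle $E^{ss}$.

\smallskip
\noindent\textbf{Step 3: Exponents.}
Let $\nu$ be an ergodic measure on $\Lambda$, and put $\chi=\int c\,d\nu$. We claim that $\chi>0$ and that the Lyapunov exponents of $\nu$ satisfy
\begin{equation}\label{eq:exponents}
\max E^{ss}<\min(0,\ \min TQ/E^{ss})\qquad\text{and}\qquad\max(0,\ \max TQ)<\min T\Sigma_2/TQ .
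\end{equation}
For a singular point, this is Lemma \ref{lem:plug}(b). Otherwise almost every orbit crosses the section with positive frequency, and we may compute with the return map. By Lemmas \ref{lem:lift}(c) and \ref{lem:plug}(d), for large $m$ each return contracts the leaves and expands the contact form by definite factors. So the exponents of $E^{ss}$ are negative and $\chi>0$.

On the section, $E^{ss}=\xi\cap T\cS$ is Lagrangian in the contact hyperplane $\xi$. The return map acts on $T\cS/E^{ss}$ by its conformal factor, so $TQ/E^{ss}$ has exponents $0$ and $\chi$. The normal bundle $\xi/E^{ss}$ is dual to $E^{ss}$ under the conformal symplectic form. Its exponents are therefore $\chi$ minus those of $E^{ss}$, and they exceed $\chi$. This proves (\ref{eq:exponents}).

Strict inequalities between exponents that hold for all ergodic measures hold uniformly, by the semi-uniform subadditive ergodic theorem \cite{SS}. This gives the expansion, contraction and domination in (d), and hence an invariant complement $E^c$. The field $Z$ is bounded along backward orbits, so it has no component in $E^{ss}$.
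\end{proof}

We now apply the persistence theorem for normally hyperbolic manifolds \cite{Fe,HPS}. Under (c) and (d), every vector field $C^1$-close to $Z$ has a forward invariant $C^1$ manifold $Q'$ that is $C^1$-close to $Q$. Moreover, $Q'$ contains every forward orbit that stays near $\Lambda$.

Hypersurfaces that are $C^2$-close have $C^1$-close characteristic vector fields. So by Remark \ref{rmk:uniform} and upper semicontinuity of chain recurrence, $\Sigma_2$ has a $C^2$-neighborhood $\cU$ in which every chain class is of one of three types.
\begin{itemize}
\item[(i)] The continuation of a singular point or closed orbit from Lemma \ref{lem:recurrence}(a).
\item[(ii)] A subset of a trapping neighborhood of $\hat\cA$, in which all invariant sets are negative.
\item[(iii)] A subset of $Q'$, in which all invariant sets are positive.
\end{itemize}
The dominated splitting of Lemma \ref{lem:recurrence}(d) also persists. We shrink $\cU$ below when necessary.

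\begin{lemma}[Density]\label{lem:density}
For $\Sigma'\in\cU$, the points that converge to a singular point are dense in $Q'$.
\end{lemma}

\begin{proof}
Suppose that an open subset of $Q'$ contains no such point. By Lemma \ref{lem:plug}(b) and upper semicontinuity, an orbit that eventually stays near one plug converges to a singular point. So all orbits from this open set cross the section infinitely often. After flowing forward, the open set contains an arc $\gamma$ in the section, close to $\Lambda$, such that the plane spanned by $\dot\gamma$ and the flow direction is close to $E^c$.

The successive returns $\gamma_j$ of $\gamma$ are connected arcs that lie over $V$, near $\cS$. By domination they stay in a cone field around $E^c$. So they are uniformly transverse to the leaves.

By Lemmas \ref{lem:plug}(c) and \ref{lem:recurrence}(c), the stable manifold of each saddle has codimension one in $Q'$. It meets the section in a disc $C^1$-close to the part $\{|x|\le1\}$ of its wall. The arc $\gamma_j$ avoids these discs. It passes through $\{|z|<1/3\}$ in some box $\cB_i$, where it is confined to $\{|x|<1\}$ by Lemma \ref{lem:boxes}. It therefore stays between two walls of that box. By uniform transversality, the lengths of the $\gamma_j$ are bounded.

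On the other hand, $\lambda(\dot\gamma)\ne0$, and $S_t\to\infty$ uniformly on $Q'$. So $|\int_{\gamma_j}\lambda|\to\infty$. This is a contradiction.
\end{proof}

\subsection{Proof Of Theorem \ref{thm:sharp}}
The isotopy leading to $\Sigma_2$ is $C^0$-small by construction. Let $\Sigma'\in\cU$.

\begin{proof}[Proof of (a)]
No class of type (i), (ii) or (iii) is neutral. The plugs miss the backward orbit of $w_0$. So in $\Sigma_2$, the unstable manifold of the negative closed orbit through $\tilde P$ meets $\Int Q$ transversely at $w_0$. This intersection persists in $\Sigma'$ and is a retrograde connection. By Corollary \ref{cor:obstruction}, $\Sigma'$ is not convex.
\end{proof}

\begin{proof}[Proof of (b)]
No chain leads from a class of type (ii) to a positive class. So $K_-$ has type (i), and $d(K_-)=0$. If $K_+$ has type (i), we are done. Otherwise let $\nu$ be an ergodic measure on $Q'$ that is not supported on a singular point. Its exponents along the strong stable bundle are negative. At points of the section, $\lambda$ is non-zero on the center plane and annihilates the flow direction. So the two center exponents are $0$ and $\int c\,d\nu$. Ruelle's inequality \cite{Ru}, applied in $Q'$, gives $h(\nu)\le\int c\,d\nu$. By ergodic decomposition, $d(K_+)\le1$.
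\end{proof}

\begin{proof}[Proof of (c)]
Let $K_-$ and $K_+$ be the negative and positive basic sets. If $K_-$ lies in a class of type (ii), there is no heteroclinic. So we may assume that $K_-$ is a singular point or closed orbit of type (i). We consider two cases.

\smallskip
\noindent\textbf{Case 1.}
Suppose that $K_+$ is a singular point or a closed orbit. Heteroclinics between the continuations of $K_-$ and $K_+$ have dimension zero. By Theorem \ref{thm:main}, they are absent from almost every nearby leaf of any foliation through $\Sigma'$.

\smallskip
\noindent\textbf{Case 2.}
Otherwise $K_+\subset Q'$, and $K_+$ contains no singular point. Fix a compact neighborhood $N$ of $K_+$ without singular points. For each $k$, the points of $Q'$ whose orbits lie in $N$ after time $k$ form a closed set, which is nowhere dense by Lemma \ref{lem:density}. So $W^s(K_+)\cap Q'$ lies in a countable union of compact nowhere dense subsets of $Q'$.

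Let $\Gamma$ be the boundary of a smooth trapping neighborhood of $\mathcal I$, transverse to the flow. It is a closed contact $(2n-1)$-manifold that separates $K_-$ from $K_+$. Define the immersed submanifolds
\[
L=W^u(K_-)\cap\Gamma\qquad\text{and}\qquad M=\Gamma\cap\bigcup_{t\ge0}\phi_{-t}(\Int Q').
\]
For $v$ tangent to $W^u(K_-)$, we have $\lambda(v)=e^{-S_{-t}}\lambda(D\phi_{-t}v)\to0$ as $t\to\infty$. So $L$ is isotropic, and $\dim L\le n-1$. The manifold $M$ is $C^1$ and has dimension $n$. The set $W^s(K_+)\cap\Gamma$ lies in a countable union $\mathcal M$ of compact nowhere dense subsets of $M$.

Choose functions $H_1,\dots,H_p$ on $\Gamma$ whose contact vector fields span $T\Gamma$ everywhere. For small $w\in\R^p$, let $\varphi_w$ be the time-one map of $\sum w_iH_i$. A $C^\infty$-small graphical deformation in a collar of $\Gamma$ has holonomy $\varphi_w$ and leaves the flow unchanged elsewhere \cite[\S2.4]{CH}. After this deformation, a heteroclinic from $K_-$ to $K_+$ exists only if $\varphi_w(L)$ meets $\mathcal M$.

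The map $(w,l)\mapsto\varphi_w(l)$ is a submersion. So
\[
I=\{(w,l)\,:\,l\in L,\ \varphi_w(l)\in M\}
\]
is a $C^1$ manifold of dimension at most $p$ that submerses to $M$. The preimage of $\mathcal M$ in $I$ is a countable union of compact nowhere dense sets. Its projection to $\R^p$ is meager. Indeed, the critical values of the projection form a countable union of compact null sets by Sard's theorem, and the projection is a local diffeomorphism at its regular points. Hence there are arbitrarily small $w$ for which $\varphi_w(L)$ misses $\mathcal M$.
\end{proof}

\end{document}
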